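\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{conjecture}{Conjecture}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\M}{\mathcal M}
\newcommand{\Ce}{\operatorname{Ce}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title{A Manin--Mumford theorem for Ceresa cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $g\ge3$. In 1983 G. Ceresa proved that the cycle $C-C^-$ of a very general curve of genus $g$ is not algebraically trivial. In this paper we show that the curves whose Ceresa cycle is torsion in the Chow group are not Zariski dense in $\M_g$. Thus the Ceresa cycle and the Gross--Schoen modified diagonal have infinite order for \emph{every} curve in a dense Zariski open set. We also prove the analogous statement modulo algebraic equivalence for the modified diagonals of curves of bounded height, with no restriction on their fields of definition.
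\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a smooth projective curve of genus $g\ge2$ over an algebraically closed field of characteristic zero, and let $\xi$ be a divisor such that $(2g-2)\xi$ is canonical. Embed $C$ in its Jacobian by $x\mapsto x-\xi$. The \emph{Ceresa cycle} is
$$\Ce(C)=[C]-(-1)_*[C].$$
It is homologically trivial. In 1983 G. Ceresa \cite{Ce} showed that it is not algebraically trivial when $C$ is very general and $g\ge3$. In 1995 B. H. Gross and C. Schoen \cite{GS} studied the \emph{modified diagonal}
$$\Delta(C)=\Delta_{123}-\Delta_{12}-\Delta_{13}-\Delta_{23}+\Delta_1+\Delta_2+\Delta_3,$$
a homologically trivial $1$-cycle on $C^3$. Here $\Delta_I$ is the product of the diagonal in the factors indexed by $I$ and of $\xi$ in the other factors. Up to torsion, neither class depends on the choice of $\xi$.

Both cycles are torsion for hyperelliptic curves. They are also torsion for some other curves and families of curves, as found by C. Qiu and W. Zhang \cite{QZ} and by J. Laga and A. Shnidman \cite{LS}. The curves with this property form a countable union of proper subvarieties of the moduli space $\M_g$. The Manin--Mumford problem for Ceresa cycles asks whether this union is Zariski dense. We show that it is not.

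\begin{theorem}\label{T1}
Let $g\ge3$. There is a dense Zariski open subset $U_g$ of $\M_g$, defined over $\Q$, such that $\Ce(C)$ and $\Delta(C)$ have infinite order modulo rational equivalence for every complex curve $C$ in $U_g$.
\end{theorem}

\begin{remark}
Z. Gao and S.-W. Zhang \cite{GZ}, R. Hain \cite{H2}, and M. Kerr and S. Tayou \cite{KT} showed that the components of \emph{positive dimension} of the torsion locus are not dense. Gao and Zhang also proved that a dense open set contains only finitely many torsion curves of each given degree over $\Q$. To our knowledge, the isolated points of unbounded degree had not been controlled. The analogous problem for sections of abelian schemes was solved by Gao and P. Habegger \cite{GH}, but the intermediate Jacobians which occur here are in general not abelian varieties.
\end{remark}

We deduce Theorem \ref{T1} from a height inequality of Gao and Zhang and the following result.

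\begin{theorem}\label{T2}
Let $g\ge3$ and $h\in\mathbb R$. The curves $C$ over $\Qb$ of genus $g$ and stable Faltings height at most $h$, for which a nonzero multiple of $\Delta(C)$ is algebraically equivalent to zero, are not Zariski dense in $\M_g$.
\end{theorem}

\begin{remark}
(a) At such a curve a certain rational $3$-form is exact, so the Cartier operator kills it modulo every large prime $p$. This gives a congruence of degree $O(p)$ in the moduli, valid to order $p$ along a solution of the Picard--Fuchs system. Since $\sum(\log p)/p$ diverges, a dense set of points of bounded height cannot satisfy all these congruences.

(b) Reduction modulo $p$ as an obstruction to coniveau appears in the work of S. Bloch and H. Esnault \cite{BE}, and sums of $(\log p)/p$ are set against a height by E. Bombieri and U. Zannier \cite{BZ}. Our estimates for Taylor coefficients and orders of vanishing are of the kind used in the theory of $G$-functions (cf. \cite{A}). H. Bachmann \cite{Ba} recently combined congruences for all large primes with a size estimate to obtain infinitely many non-Wieferich primes.
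\end{remark}

Section 2 derives Theorem \ref{T1} from Theorem \ref{T2}, and Section 3 contains the proof of Theorem \ref{T2}.

The Zilber--Pink philosophy suggests a stronger statement.

\begin{conjecture}
Theorem \ref{T2} holds without the bound on the height.
\end{conjecture}

\begin{remark}
Our argument needs an actual algebraic equivalence. It does not apply to curves for which only the complex Abel--Jacobi image of the cycle is assumed to be torsion.
\end{remark}

\section{Proof of Theorem 1.1}

We use two known results.

\begin{lemma}[S.-W. Zhang {\cite[Theorem 1.5.5]{Z}}]\label{Zh}
The cycle $\Ce(C)$ is torsion modulo rational equivalence if and only if $\Delta(C)$ is.
\end{lemma}

\begin{lemma}[Gao and Zhang {\cite[Theorem 1.1]{GZ}}]\label{GZ}
Let $g\ge3$. There are a dense Zariski open subset $\M_g^{\rm amp}$ of $\M_g$ and constants $\varepsilon,c>0$ such that
$$\langle\Delta(C),\Delta(C)\rangle\ge\varepsilon\,h_{\rm Fal}(C)-c
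\qquad\text{for all }C\in\M_g^{\rm amp}(\Qb),$$
where $\langle\ ,\ \rangle$ is the Beilinson--Bloch height pairing.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $\mathcal T$ be the set of curves over $\Qb$ for which $\Delta(C)$ is torsion. A torsion class has height zero, so $h_{\rm Fal}\le c/\varepsilon$ on $\mathcal T\cap\M_g^{\rm amp}$. By Theorem \ref{T2} this intersection is not Zariski dense, and hence neither is $\mathcal T$. As $\mathcal T$ is Galois stable, the complement $U_g$ of its closure is defined over $\Q$.

Let $C$ be a complex curve with $\Delta(C)$ torsion. The curve and the rational equivalence spread out over an irreducible $\Qb$-variety. After this variety is shrunk, all its $\Qb$-points map into $\mathcal T$. Thus $C$ lies in the closure of $\mathcal T$, that is, outside $U_g$. The assertion on $\Ce(C)$ follows from Lemma \ref{Zh}.
\end{proof}

\section{Proof of Theorem 1.2}

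Put $e=3g-3$ and $r=\binom{2g}3-2g$. Choose a smooth irreducible affine $\Q$-scheme $S$ with an \'etale map to the moduli stack, and let $\mathcal C\to S$ be the family of curves. We shall replace $S$ by dense open subsets without further comment. Take relative regular differentials $\alpha_1,\alpha_2,\alpha_3$ which are linearly independent on each fibre. We use cycles with rational coefficients and take $\xi=\operatorname{div}(\alpha_1)/(2g-2)$. Let $X\to S$ be the fibre cube of $\mathcal C$, and let $Z$ be the relative modified diagonal, with support $|Z|$. The symmetric group $S_3$ acts on $X$ and fixes $Z$.

For $s\in S(\C)$ let $V_s$ be the space of $S_3$-invariant classes in
$$H^3(X_s\setminus|Z_s|)\cong H_3(X_s,|Z_s|)$$
whose residue (that is, boundary) is a multiple of $Z_s$. It contains $H^3(X_s)^{S_3}$ as a hyperplane. Let $E_1$ be the sum of the three diagonal divisors of $X$, and let $E_2=\sum_k{\rm pr}_k^*\xi$. Let $I_s$ be spanned by the products of the classes of $E_1,E_2$ with $H^1(X_s)^{S_3}$. By Macdonald's description of the cohomology of symmetric products \cite{M},
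$$H^3(X_s)^{S_3}/I_s\cong\textstyle\bigwedge^3H^1(\mathcal C_s)\big/H^1(\mathcal C_s),$$
and this space has dimension $r$.

In algebraic de Rham cohomology the spaces $V_s/I_s$ form a vector bundle on $S$, with its Gauss--Manin connection. Choose a basis $v_0,\ldots,v_r$ such that $v_0$ has residue $Z$ and the other $v_i$ have residue zero. Since $I_s$ has no part of type $(3,0)$, we may take for $v_1$ the class of
\begin{equation}\label{hol}
\bar\alpha_1\wedge\bar\alpha_2\wedge\bar\alpha_3,\qquad\text{where }\bar\alpha=\sum_{k=1}^3{\rm pr}_k^*\alpha.
\end{equation}
Let $Y$ be a dense affine open subset of $X$ which avoids $|Z|$, $E_1$ and $E_2$. The classes in $I$ vanish on $Y$, so restriction gives a horizontal map $V/I\to H^3_{\rm dR}(Y/S)$.

After shrinking $S$ and $Y$, we may write $S=\operatorname{Spec}(A\otimes\Q)$ and $Y=\operatorname{Spec}(B\otimes\Q)$ with
$$A=\Z[1/N][u_1,\ldots,u_e,1/H][w],\qquad B=A[x_1,x_2,x_3,1/H'][w'].$$
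Here $H\in\Z[u]$ is primitive and one coefficient of $H'\in A[x]$ is a unit. The elements $w$ and $w'$ have monic minimal polynomials over $\Z[u]$ and $A[x]$ respectively. The ring $A$ is \'etale over $\Z[1/N][u]$, and $B$ is \'etale over $A[x]$. Let $d$ be the degree of $w$ over $\Q(u)$. We enlarge $N$ whenever finitely many identities or properties are to hold over $\Z[1/N]$. The \emph{degree} of an element of $A$ means its least degree as a polynomial in the generators $u_1,\ldots,u_e,1/H,w$. For $s\in S(\Qb)$ we denote by $h(s)$ the absolute logarithmic Weil height of the vector of values of these generators.

The derivations $\partial_a=\partial/\partial u_a$ and $\delta_k=\partial/\partial x_k$ act on $B$ and commute. Represent the restriction of $v_i$ to $Y$ by $f_i\,dx_1\wedge dx_2\wedge dx_3$ with $f_i\in B$, using the form \eqref{hol} for $i=1$. The section $v_0+\sum_{i=1}^ry_iv_i$ is horizontal exactly when
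\begin{equation}\label{sys}
\partial_a\mathbf y=M_a\mathbf y\quad(1\le a\le e),\qquad\mathbf y=(1,y_1,\ldots,y_r)^{\rm T},
\end{equation}
for certain matrices $M_a$ over $A$ with zero first row. We regard $y_1,\ldots,y_r$ as indeterminates, extend the $\partial_a$ to $B[y]$ by \eqref{sys}, and put $\delta_ky_i=0$. These derivations still commute because the connection is integrable. Set
$$F=f_0+y_1f_1+\cdots+y_rf_r\in B[y].$$
Call $s\in S(\Qb)$ \emph{special} if a nonzero multiple of $Z_s$ is algebraically trivial.

\begin{lemma}\label{geo}
{\rm (i)} For each $a$ we have $\partial_aF\in\delta_1B[y]+\delta_2B[y]+\delta_3B[y]$.

{\rm (ii)} Let $\mathcal K$ be the fraction field of $A$. Every nonzero finite-dimensional $\mathcal K$-subspace of $\mathcal K[y]$ which is stable under the $\partial_a$ contains $1$.

{\rm (iii)} If $s$ is special, then there are $b\in\Qb^r$ and $g_1,g_2,g_3\in\Qb(Y_s)$ with
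\begin{equation}\label{exact}
F(s,b)=\delta_1g_1+\delta_2g_2+\delta_3g_3.
\end{equation}
\end{lemma}

\begin{proof}
(i) We have $H^3_{\rm dR}(Y/S)=(B/\sum_k\delta_kB)\otimes\Q$, and its connection is induced by the $\partial_a$. So (i) says that restriction to $Y$ is horizontal.

(ii) Fix a connected component of $S(\C)$. The image of its fundamental group has finite index in the mapping class group. An element of the Torelli group acts trivially on $H^3(X_s)$. Hence it acts by a translation on the affine space of classes in $V_s/I_s$ with residue $Z_s$. This translation is the monodromy of the primitive part of the normal function of $Z$. That part is a nonzero rational multiple of the primitive Ceresa normal function \cite{CvG}, whose monodromy on the Torelli group is twice the Johnson homomorphism \cite{H1}. The image of the Johnson homomorphism is a lattice in $\bigwedge^3H_1/H_1$ \cite{J}. Thus the Zariski closure of the monodromy group contains all translations. This remains true on every dense Zariski open subset.

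A subspace as in (ii) defines a subbundle with connection over such a subset. Each of its fibres is a nonzero space of polynomial functions on the affine space above. It is stable under monodromy, hence under all translations, and so it contains the constants. Therefore the subbundle contains the section $1$.

(iii) An algebraic equivalence is given by a family of $1$-cycles over a connected curve. This family sweeps out a closed subset $E\subset X_s$ of dimension at most $2$, defined over $\Qb$. Enlarge $E$ so that it contains $|Z_s|$ and is stable under $S_3$. Then $Z_s$ bounds a rational $3$-chain in $E$. Averaging over $S_3$ gives a class in $V_s$ with residue $Z_s$ which vanishes on $X_s\setminus E$ (cf. \cite{BO}).

In de Rham cohomology these are linear conditions over $\Qb$, so such a class exists over $\Qb$. Write it as $v_0+\sum b_iv_i$ modulo $I_s$. The form $F(s,b)\,dx_1\wedge dx_2\wedge dx_3$ is then exact on any affine open subset of $Y_s\setminus E$, which proves \eqref{exact}.
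\end{proof}

For each special $s$ fix $b$ as in (iii), and a number field $K$ over which $s$, $b$ and the $g_k$ are defined. We have the Taylor homomorphism
$$\tau_s:A[y]\to K[[t_1,\ldots,t_e]],\qquad
\tau_s(P)=\sum_{\nu}(\partial^\nu P)(s,b)\,\frac{t^\nu}{\nu!}.$$

The next lemma is the main step.

\begin{lemma}\label{car}
There is a constant $C_0\ge1$ and, for each large prime $p$, a polynomial $\Psi_p\in\Z[u,y]$ with the following properties.

{\rm (i)} $\Psi_p\not\equiv0\pmod p$, $\deg_u\Psi_p\le C_0p$ and $\deg_y\Psi_p\le C_0$.

{\rm (ii)} If $s$ is special and $p$ is large in terms of $s$, then the coefficients of $\tau_s(\Psi_p)$ of total order less than $p$ are divisible by $p$ at every place of $K$ above $p$.
\end{lemma}

\begin{proof}
Let $T=(\delta_1\delta_2\delta_3)^{p-1}$. The derivation $\delta_k^p$ vanishes on every \'etale algebra over a polynomial ring in $x$ of characteristic $p$. So $T\delta_k\equiv0\pmod p$, and Lemma \ref{geo}(i) gives
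\begin{equation}\label{hor}
\partial_a(TF)\equiv0\pmod p\qquad(1\le a\le e).
\end{equation}
Each $\delta_k$ raises the degree in the generators of $B$ by a bounded amount. Hence for some $m=O(p)$ we have
\begin{equation}\label{coef}
H'^{\,m}\,TF=\sum_{\beta,l}\ell_{\beta,l}\,x^\beta w'^{\,l}.
\end{equation}
Here $l$ is less than the degree of the minimal polynomial of $w'$. The $\ell_{\beta,l}\in A[y]$ have degree at most $1$ in $y$, and their coefficients have degree $O(p)$.

Let $s$ be special. Take $p$ so large that it is unramified in $K$, that $s$ and $b$ are integral above $p$, and that \eqref{exact} can be reduced at each place above $p$. Let $\kappa$ be the residue field at such a place. By \eqref{exact}, $TF(s,b)=0$ in $B\otimes_A\kappa$. The ring $R=\kappa[t]/(t_1,\ldots,t_e)^p$ is an $A[y]$-algebra through $\tau_s$. Taylor expansion gives a homomorphism of flat $R$-algebras
$$B\otimes_AR\longrightarrow(B\otimes_A\kappa)[t]/(t_1,\ldots,t_e)^p.$$
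It is the identity modulo the nilpotent ideal $(t_1,\ldots,t_e)$, so it is an isomorphism. By \eqref{hor} it sends $TF$ to $TF(s,b)=0$. Thus $TF$ vanishes in $B\otimes_AR=R[x,1/H'][w']$. Since $H'$ has a unit coefficient, it is not a zero divisor in $R[x]$. Comparing coefficients in \eqref{coef}, we find that
\begin{equation}\label{van}
\tau_s(\ell_{\beta,l})=0\ \text{ in }R\qquad\text{for all }\beta,l.
\end{equation}

Next we show that these relations are not trivial. For large $p$ the ring $A/pA$ is a product of at most $d$ domains, and the spectrum of each is \'etale over the moduli stack in characteristic $p$. The geometric generic curve of each component is therefore ordinary \cite{Ko}. This means that the Cartier operator $\mathbf c$ is bijective on its regular differentials. Consequently
$$\mathbf c(\bar\alpha_1\wedge\bar\alpha_2\wedge\bar\alpha_3)
=\overline{\mathbf c\alpha_1}\wedge\overline{\mathbf c\alpha_2}\wedge\overline{\mathbf c\alpha_3}\ne0,$$
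because $\mathbf c\alpha_1,\mathbf c\alpha_2,\mathbf c\alpha_3$ are linearly independent. In the coordinates $x$ the left side is $(-Tf_1)^{1/p}dx_1\wedge dx_2\wedge dx_3$ (cf. \cite{Ka}). So on each component the coefficient of $y_1$ in some $\ell_{\beta,l}$ is nonzero.

For $p>d$, a vector space over $\F_p$ is not a union of $d$ proper subspaces. Hence there is an $\F_p$-linear combination $\ell$ of the $\ell_{\beta,l}$ in which the coefficient $c$ of $y_1$ is nonzero on every component. Take the norm of $\ell$ from $(A/pA)[y]$ to $\F_p[u,1/H][y]$. Its coefficient of $y_1^d$ is the norm of $c$, which is nonzero. Multiply the norm of $\ell$ by a power $H^{O(p)}$ to clear its denominator, and lift the result to $\Psi_p\in\Z[u,y]$ without changing the degrees. Then (i) holds. Since $\ell$ divides its norm, (ii) follows from \eqref{van}.
\end{proof}

For $P\in\Z[u,y]$ let $\|P\|$ be the largest absolute value of its coefficients. Let $\mathcal P(D,L)$ be the lattice of all $P\in\Z[u,y]$ of total degree at most $D$ in $u$ and at most $L$ in $y$.

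\begin{lemma}\label{liou}
There is a constant $C_1$, depending only on $A$ and \eqref{sys}, with the following property. Let $s$ be special, let $L\ge1$, and let $D$ be large in terms of $L$ and $s$. Let $P\in\mathcal P(D,L)$, and let $\gamma$ be a nonzero coefficient of $\tau_s(P)$ of total order at most $D/L$. Suppose that, for each $p$ in a finite set of primes greater than $D/L$, the number $\gamma$ is divisible by $p^{j_p}$ at all places above $p$. Then
\begin{equation}\label{L}
\sum_pj_p\log p\le\log\|P\|+C_1(1+h(s))D+L\,h(b).
\end{equation}
\end{lemma}

\begin{proof}
In this proof $C$ denotes constants depending only on $A$ and \eqref{sys}. Put $n=\lfloor D/L\rfloor$ and $d_n=\operatorname{lcm}(1,\ldots,n)$. Define matrices $G_\nu$ by $\partial^\nu\mathbf y=\nu!\,G_\nu\mathbf y$. By induction, the entries of $\nu!\,G_\nu$ are integer polynomials in $1/N$ and the generators of $A$, of degree at most $C|\nu|$. The sum of the absolute values of their coefficients is at most $C^{|\nu|}|\nu|!$.

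For almost all $p$, the Gauss--Manin connection of a smooth projective family has generic $p$-adic radius of convergence $1$ (see \cite[Appendix to Chapter V]{A} and \cite{AB}). This property passes to subquotients and extensions. So we may assume that \eqref{sys} has it for all $p\nmid N$. For a system of rank $r+1$ with integral matrix and generic radius $1$, the theorem of Dwork and Robba \cite{DR} states that the matrix of the $m$th divided derivative becomes integral on multiplication by $d_m^{\,r}$. Apply this to each $\partial_a$ and use Leibniz's rule, noting that $\partial_a^m/m!$ preserves the \'etale algebra $A$. With $q=d_n^{\,er}\le C^n$ we find that $qG_\nu$ has entries in $A$ for $|\nu|\le n$.

Multiply such an entry by $H^{Cn}$ and write it in the basis $1,w,\ldots,w^{d-1}$. The coefficients are polynomials in $u$ of degree at most $Cn$. By Gauss's lemma they lie in $\Z[1/N][u]$.

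For a place $v$ of $K$, let $|\cdot|_v$ extend the usual absolute value of $\Q$. Let $\mu_v$ be the maximum of $1$ and the absolute values of the generators of $A$ at $s$. We use the last paragraph when $v\nmid N\infty$, and the first paragraph when $v\mid N\infty$. In both cases the coefficients of $q\,\tau_s(y_i)$ of order at most $n$ are bounded by
$$\max(1,|b|_v)\,(c_v\mu_v)^{Cn}.$$
Here $c_v\ge1$ depends only on the place of $\Q$ below $v$, and $c_v=1$ for $v\nmid N\infty$. Now $\tau_s(u_a)=u_a(s)+t_a$ and $nL\le D$. It follows that
$$|q^L\gamma|_v\le\max(1,|b|_v)^L(c_v\mu_v)^{CD}\times
\begin{cases}\|P\|&\text{if }v\mid\infty,\\1&\text{otherwise.}\end{cases}$$
At infinite places we have absorbed into $c_v^{CD}$ a factor $2^D$ and the number of terms, which is polynomial in $D$ for fixed $L$. At the places above the given primes we use instead $|q^L\gamma|_v\le p^{-j_p}$. The product formula now yields \eqref{L}.
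\end{proof}

\begin{lemma}\label{zero}
Let $L\ge1$ and $\rho=\binom{L+r}r$. There is a constant $C_2=C_2(L)$ with the following property. For every $D\ge1$ and every nonzero $P\in\mathcal P(D,L)$, there is a nonzero $Q\in\Q[u]$ of degree at most $C_2D$ such that
$$\ord_{u(s)}Q\ge\ord\tau_s(P)-\rho\qquad\text{for all special }s.$$
\end{lemma}

\begin{proof}
The polynomials of degree at most $L$ in $\mathcal K[y]$ form a space of dimension $\rho$, which is stable under the $\partial_a$. Hence the span of the $\partial^\nu P$ with $|\nu|<\rho$ is stable too. By Lemma \ref{geo}(ii) it contains $1$.

Choose a basis $P_1,\ldots,P_k$ of this span among the $\partial^\nu P$ with $|\nu|<\rho$. Their coefficients lie in $A$ and have degree $D+O_L(1)$. Let $a_0$ be a nonzero $k\times k$ minor of the matrix of these coefficients. It has degree $O_L(D)$, and Cramer's rule gives
$$a_0=a_1P_1+\cdots+a_kP_k\qquad\text{with }a_1,\ldots,a_k\in A.$$
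As $\tau_s$ turns $\partial_a$ into $\partial/\partial t_a$, we obtain $\ord\tau_s(a_0)\ge\ord\tau_s(P)-\rho$. Let $Q$ be the norm of $a_0$ to $\Q[u,1/H]$, multiplied by a power $H^{O_L(D)}$ which clears its denominator. Then $Q\ne0$, $\deg Q=O_L(D)$, and $a_0$ divides $Q$ in $A\otimes\Q$.
\end{proof}

\begin{lemma}[M. Waldschmidt {\cite[Lemme 7.5.2]{W}}]\label{wald}
Suppose that a finite subset of $\C^e$ lies on no hypersurface of degree less than $\omega$. Then every nonzero polynomial which vanishes to order at least $m$ at each of its points has degree at least $m\omega/e$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{T2}]
(i) Suppose that the curves in the theorem are Zariski dense. The map from $S$ to the moduli space of principally polarized abelian varieties is quasi-finite by Torelli's theorem. A set of bounded Faltings height in that space has bounded Weil height \cite{F}. So there is a constant $h_0$ such that the special points with $h(s)\le h_0$ are dense in $S$. Their images $u(s)$ are dense in $\mathbb A^e$.

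Put $\eta=1/(2e+2r)$, and fix an integer $L$ so large that
\begin{equation}\label{choice}
\frac\eta{4C_0}\Big(\log\frac{\eta L}{C_0}-4\Big)\ge C_1(1+h_0)+1.
\end{equation}
Next fix an integer $\omega>eLC_2(L)$. By density there is a finite set $\Sigma$ of special points with $h(s)\le h_0$ such that $u(\Sigma)$ lies on no hypersurface of degree less than $\omega$. From now on $L$ and $\Sigma$ are fixed, and $D$ is a sufficiently large integer.

For the primes $p$ with $D/L<p\le\eta D/C_0$ put
$$j_p=\Big\lfloor\frac{\eta D}{C_0p}\Big\rfloor,\qquad J=\sum_pj_p\log p.$$
Since $\lfloor z\rfloor\ge z/2$ for $z\ge1$, Mertens' estimate $|\sum_{p\le z}(\log p)/p-\log z|\le2$ and \eqref{choice} give
\begin{equation}\label{gain}
\frac J2\ge\big(C_1(1+h_0)+1\big)D.
\end{equation}

(ii) Now we construct an auxiliary polynomial. Let
$$\mathcal P=\mathcal P(D,L),\qquad\mathcal P'=\mathcal P(D-\lfloor\eta D\rfloor,\,L-\lfloor\eta L\rfloor),$$
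and let $\mathcal N$ and $\mathcal N'$ be their ranks. Then $\mathcal N'/\mathcal N\ge(1-\eta)^{e+r}\ge1/2$.

For each prime $p$ as above we have $C_0pj_p\le\eta D$ and $C_0j_p\le\eta L$. Hence $\Psi_p^{j_p}\mathcal P'\subset\mathcal P$ by Lemma \ref{car}(i). Multiplication by $\Psi_p^{j_p}$ is injective modulo $p$, so the lattice
$$\Lambda_p=p^{j_p}\mathcal P+\Psi_p^{j_p}\mathcal P'$$
has index $p^{j_p(\mathcal N-\mathcal N')}$ in $\mathcal P$. Thus $\bigcap_p\Lambda_p$ has index at most $\exp(\mathcal NJ/2)$. By Minkowski's theorem it contains a polynomial $P\ne0$ with
\begin{equation}\label{small}
\log\|P\|\le\frac J2.
\end{equation}

(iii) Let $s\in\Sigma$, and let $\gamma$ be a coefficient of $\tau_s(P)$ of total order at most $D/L$. Each of our primes $p$ exceeds $D/L$. So Lemma \ref{car}(ii) applies, and the coefficients of order at most $D/L$ of all series in $\tau_s(\Z[u,y])$ are integral above $p$. As $P\in\Lambda_p$, the number $\gamma$ is divisible by $p^{j_p}$ at every place above $p$. If $\gamma\ne0$, then \eqref{L} and \eqref{small} give
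$$\frac J2\le C_1(1+h_0)D+L\,h(b).$$
This contradicts \eqref{gain} for large $D$, because $b$ takes only finitely many values as $s$ runs over $\Sigma$. Therefore $\ord\tau_s(P)>D/L$ for all $s\in\Sigma$.

By Lemma \ref{zero}, some nonzero polynomial of degree at most $C_2D$ vanishes to order at least $D/L-\rho$ at every point of $u(\Sigma)$. Lemma \ref{wald} then shows that
$$C_2D\ge\frac\omega e\Big(\frac DL-\rho\Big).$$
Letting $D\to\infty$ we get $\omega\le eLC_2$, contrary to the choice of $\omega$. This proves Theorem \ref{T2}.
\end{proof}

\end{document}
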